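# Quasi-transitive graphs are coarsely planar or contain fat infinite cliques

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

A *K-fat model* of a graph H in a graph X consists of connected branch sets U_u for u ∈ V(H), and paths P_e joining U_u to U_w for e = uw ∈ E(H). Any two of these sets must be at distance greater than K, except for a path and the two branch sets it joins. H is an *asymptotic minor* of X if it has a K-fat model for every K. Write K_ω for the countably infinite clique.

**Previous results.** Let X be connected, locally finite and quasi-transitive. MacManus [M1, M2] proved that if X is quasi-isometric to a planar graph, then it is quasi-isometric to a planar Cayley graph of one of the groups

(∗)  1, ℤ, F₂, ℤ², Π, ℤ²∗ℤ², Π∗Π, ℤ²∗Π,

where Π is a closed hyperbolic surface group. Georgakopoulos and Papasoglu [GP, Conj. 9.3] conjectured that X is quasi-isometric to a planar graph as soon as it excludes some finite graph as an asymptotic minor. The best previous results I know of are the following.

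- The conjecture holds for Cayley graphs of finitely presented groups [M3].
- Its conclusion holds if X is quasi-isometric to a graph with no K_ω minor [M4, October 2026]. This extends [Th, EGL, EG].

The second result does not formally imply the conjecture, since excluding a fat minor does not in general give a quasi-isometry to a minor-free graph [DHIM, AD]. We prove the conjecture in full, in a stronger form.

**Theorem A.** *Let X be a connected, locally finite, quasi-transitive graph. Exactly one of the following holds.*

1. *X is quasi-isometric to a planar Cayley graph of one of the groups (∗).*
2. *X contains a K-fat model of K_ω for every K.*

Asymptotic minors are preserved by coarse embeddings, so the two alternatives exclude each other. Together with [M1, Cor. D], the theorem gives:

**Corollary B.** *Such a graph X is quasi-isometric to a planar graph if and only if some countable graph (equivalently K₅, equivalently K₃,₃) is not an asymptotic minor of X. A finitely generated group either is virtually a free product of free and surface groups, or has every countable graph as an asymptotic minor.*

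**Method.** Sections 3 and 4 treat accessible graphs. We show that random rays are cyclically ordered, which produces a convergence action on the circle. Sections 5–8 prove accessibility. Inside an inaccessible X we build a fat copy of a graph quasi-isometric to a quasi-transitive graph, and then apply [M4].

Ray graphs and pebble moves come from Bowler et al. [B+]. Random paths with few collisions were used to find induced and fat minors in [KL, BLPP]. The convergence theorem plays the same role as in [M2].

## 2. Conventions and quoted results

For a vertex set A, let N_r(A) be its closed r-neighbourhood, and let ∂A be the set of vertices outside A with a neighbour in A. Two sets are *apart* if they are disjoint and no edge joins them.

A graph has *short cycles* if its mod 2 cycle space is generated by cycles of bounded length. This is a quasi-isometry invariant, and finitely presented groups have it. A graph is *accessible* if, for some k, any two ends can be separated by k vertices.

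Groups are closed subgroups of Aut(X), and P_A is the stabiliser of A in P. A set is *cocompact* if it is invariant with finitely many orbits. A group is *locally elliptic* if its compactly generated subgroups have finite orbits, and *horocyclic* if it is locally elliptic and noncompact. We use the following standard facts.

- **(G1)** Let W be P-cocompact. Each component of W is cocompact under its stabiliser, which is compactly generated. So the components are finite if P is locally elliptic. For a component U of X−W, the sets ∂U and U∩N_r(W) are P_U-cocompact.
- **(G2)** Let P preserve a connected set U, and let ∅ ≠ W ⊂ U be cocompact. If P is compactly generated, then W lies in a connected cocompact subset of U. If every component of U−W has compactly generated stabiliser, then P is compactly generated.
- **(G3)** If a horocyclic group preserves a connected set U, its orbits in U converge to a single end of U. Otherwise it would contain a translation [Ha1].
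- **(G4)** If P acts on a connected, locally finite graph with compact open stabilisers and finitely many orbits, that graph coarsely embeds in X.

We also quote these results about connected, locally finite, quasi-transitive graphs Y, and the convergence theorem.

- **(Q1)** If Y is recurrent, every closed quasi-transitive subgroup of Aut(Y) has a compact open normal subgroup with quotient virtually ℤ^d, where d ≤ 2 [W, §5; Tr].
- **(Q2)** A discrete convergence group of the circle is virtually Fuchsian [Tu, Ga, CJ].
- **(Q3)** If Y has short cycles, it is accessible [H1].
- **(Q4)** An accessible Y has a canonical tree decomposition into connected parts with at most one end, each cocompact under its stabiliser [TW]. If every one-ended part is quasi-isometric to ℝ² or ℍ², then Y is quasi-isometric to a group in (∗) [H2; M2, §2].
- **(Q5)** If Y is quasi-isometric to a graph with no K_ω minor, it is quasi-isometric to a group in (∗) [M4, Thm. A; M2].

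**Standing assumption.** X is connected, locally finite and quasi-transitive, and has no κ-fat model of K_ω, for some integer κ ≥ 1.

## 3. Ray graphs

A *ray* is a one-way infinite walk that visits each vertex finitely often. A family of rays is *spread* if they converge to the same end and any two have tails at distance greater than 3κ.

For a finite spread family 𝒮, define a graph Γ(𝒮) on 𝒮. A *witness* for a pair of rays is a path between them at distance greater than κ from the other rays of 𝒮. Two rays are adjacent if they have witnesses outside every finite set.

**Lemma 3.1.** *Let ℛ be a spread family. There is m such that the following hold for every finite 𝒮 ⊂ ℛ.*

*(a) Γ(𝒮) is connected.*

*(b) For 𝒮′ ⊂ 𝒮, two rays are adjacent in Γ(𝒮′) if and only if they are joined in Γ(𝒮) by a path with no inner vertex in 𝒮′.*

*(c) All but m vertices of Γ(𝒮) lie on one path consisting of vertices of degree 2. In particular, degrees are at most m+2.*

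*Proof.* Far out, the κ-neighbourhoods of the rays are more than κ apart. Follow a far-out path between two rays. Each passage from one neighbourhood to the next, extended by geodesics to the two rays, is a witness. Pigeonholing over paths further and further out gives (a) and the forward direction of (b). For the converse, concatenate witnesses along the intermediate rays.

For (c), let T_k be a path on 2k+1 vertices with a pendant edge at its middle vertex. Suppose that for every k some Γ(𝒮) contains K_{1,k} or T_k. We build a κ-fat K_ω in stages.

At each stage the model is finite, and each branch set ends on its own ray, whose remaining tail is reserved for it. Regard the branch set as a pebble on that ray. In a ray graph containing all occupied rays we have two operations:

- move a pebble to an adjacent free ray, extending its branch set along a witness;
- join two pebbles on adjacent rays, using a witness as the edge path.

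We always choose the witness so far out that it, and the tails beyond it, are more than κ from everything already built. This preserves fatness.

By (a), k pebbles can be moved onto any k rays. In K_{1,k}, put them on the leaves and move any chosen one to the centre. In T_k, put them on the long path, slide a chosen one into the pendant vertex, and slide any other to the middle. So any two pebbles can be joined. Adding pebbles one at a time gives a κ-fat K_ω, a contradiction.

Hence, for some k, no Γ(𝒮) contains K_{1,k} or T_k. Take a longest path v₁…v_ℓ, and let 2k < i ≤ ℓ−2k. Suppose v_i has a third neighbour w. If w is off the path, or more than k steps from v_i along it, then w is the pendant vertex of a T_k. Otherwise, say w = v_j with i+1 < j ≤ i+k. Then the path …v_{i−1}v_i v_j v_{j+1}… with pendant vertex v_{i+1} contains a T_k. So v_i has degree 2. By maximality, all other vertices are within 4k of an end of the path. Degrees are less than k, so (c) follows. ∎

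## 4. Groups with one limit end

Call a group *pointed* if its orbits accumulate at no more than one end of X. Closed subgroups inherit this property. Two rays *diverge* if, for every r, only finitely many pairs of their vertices are within distance r.

**Lemma 4.1.** *Let H be pointed, let Y ⊂ X be connected, H-cocompact and transient, and let o ∈ Y. There are a probability measure μ on rays in Y and a measurable map θ from rays to ℝ/ℤ with these properties.*

*(a) μ is H_o-invariant, gμ is equivalent to μ for all g ∈ H, and h(y) = μ{R : y ∈ R} is square-summable.*

*(b) θ sends μ to Lebesgue measure.*

*(c) Almost surely, independent μ-rays diverge. For any finite set 𝒮 of them, Γ(𝒮) is a path or cycle whose cyclic order is that of θ(𝒮).*

*Proof.* For x ∈ Y, the unit current flow from x to infinity in Y is acyclic and has finite energy. Following it at random gives a ray that uses each edge with probability at most the flow through it [LP, §3.1]. Call its law μ_x. The hitting functions of the μ_x have uniformly bounded ℓ² norm. Put μ = Σ c_x μ_x, with positive H_o-invariant weights of sum 1. This gives (a).

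Let M_r be the operator that sums over r-balls; it is bounded on ℓ²(X). For two independent rays, the expected number of pairs of vertices within distance r is ⟨h, M_r h⟩ < ∞. So an independent sequence is almost surely pairwise diverging, and hence spread.

Call a quadruple of rays a *claw* if its ray graph has a vertex of degree 3. By Lemma 3.1(b), four vertices on the path of Lemma 3.1(c) never form a claw. So the proportion of claws among the first n rays tends to 0 almost surely. Taking expectations, claws have probability 0.

Thus every Γ(𝒮) is connected with degrees at most 2. By Lemma 3.1(b), the resulting cyclic orders are compatible up to reversal. Use three generic rays to orient and cut them, which gives a linear order < defined almost everywhere. Set θ(R) = μ{R′ : R′ < R}. By exchangeability, ∫θ^k dμ = 1/(k+1) for all k, so θ is uniform. It is almost surely monotone and has no ties. ∎

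**Proposition 4.2.** *Let Y ⊂ X be connected and cocompact under a pointed group H. Then Y is quasi-isometric to ℤ^d with d ≤ 2, or to a finitely generated Fuchsian group. In particular, Y has short cycles, and if Y is one-ended it is quasi-isometric to ℝ² or ℍ².*

*Proof.* By (Q1), assume Y is transient. For g ∈ H and independent rays R_i, the sequences θ(R_i) and θ(gR_i) are almost surely dense, and have the same cyclic order up to reversal. So there is a unique circle homeomorphism ĝ with θ∘g = ĝ∘θ almost everywhere. The map g ↦ ĝ is a homomorphism.

*Claim.* If g_n o → ∞ and R, R′ are independent, then the distance between θ(g_nR) and θ(g_nR′) tends to 0 in probability.

Let J be a path joining the starting points of R and R′, and let R₁, R₂, … be further independent rays. We have ⟨h, M_κ(g_n h)⟩ → 0, and h vanishes at infinity. So every subsequence has a further subsequence along which, almost surely, g_n(R∪J∪R′) eventually avoids each finite set and each N_κ(R_i).

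Fix 𝒮 = {R₁,…,R_k}. In Γ(𝒮∪{g_nR}), the ray g_nR has a neighbour a_n ∈ 𝒮. Similarly g_nR′ has a neighbour b_n ∈ 𝒮. Suppose a pair (a,b) occurs infinitely often as (a_n,b_n). Joining witnesses through g_n(R∪J∪R′) shows that a and b are equal or adjacent in Γ(𝒮). So the distance in the claim is eventually at most three times the largest gap in θ(𝒮). Letting k → ∞ proves the claim.

Along a subsequence, ĝ_n therefore pushes Lebesgue measure towards a point mass at some b. For any open arc I around b, the preimage under ĝ_n of the complement of I is an arc whose length tends to 0. This is the convergence property. In particular, the kernel N of the action has finite orbits in Y.

The profinite group H_o preserves Lebesgue measure, so it maps to O(2). This map is continuous, because θ can be approximated in measure by functions depending on finitely many cylinder sets. Its image is therefore finite, so N is compact and open. Thus H/N is a discrete convergence group, and it is finitely generated and quasi-isometric to Y. Apply (Q2). ∎

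The stabiliser of a one-ended part in (Q4) is pointed. Hence:

**Corollary 4.3.** *If X is accessible, it is quasi-isometric to a group in (∗). In particular, it has short cycles.*

It remains to prove that X is accessible. This needs three more facts about pointed groups.

**Lemma 4.4.** *Let P be pointed and W ≠ ∅ cocompact. Only finitely many components of X−W have horocyclic stabiliser. So if there is one, P is horocyclic.*

*Proof.* Let U be such a component. By (G2), there are nested components U = U₀ ⊃ U₁ ⊃ … of the graphs X−N_j(W), all with horocyclic stabilisers. Choose a ray R_U with a tail in every U_j. Its distance from X−U tends to infinity. Each U_j contains infinitely many points of a P_U-orbit, so R_U converges in U to the end given by (G3). These rays form a spread family.

Suppose there are infinitely many such components, and fix one, A. We show that R_A has unbounded degree in ray graphs, contrary to Lemma 3.1. Note that far-out points of a fixed cocompact subset of U can be joined to R_U far out inside U.

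Suppose first that all P_A-orbits of these components are finite. Then P_A∩P_B is noncompact for every other such component B. Far-out translates of a fixed A–B path under this group stay near W. They extend to witnesses for R_A and R_B in any finite family.

Otherwise, compact subgroups F ≤ P_A have arbitrarily large orbits FB. There are far-out paths from A to B. Take the subpath from the last vertex in A to the next vertex in a member of FB, and translate it by F. This gives witnesses joining R_A to every other ray in the family indexed by {A}∪FB. ∎

**Lemma 4.5.** *If a pointed group L preserves two connected sets U, V with d(U,V) > κ, then L is compactly generated or horocyclic.*

*Proof.* Suppose not. For a compactly generated open subgroup H ≤ L, choose connected H-cocompact sets Y ⊂ U and Y′ ⊂ V.

*Case 1: some such Y is transient.* Use Lemma 4.1. Since Y and Y′ are at finite Hausdorff distance, each ray R in Y determines an end e(R) of Y′.

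Fix generic rays b and d. By Lemmas 3.1(b) and 4.1(c), adjacency of R and R′ in Γ({R,R′,b,d}) divides almost all rays into at most three classes. Each of the two arcs between θ(b) and θ(d) corresponds to a union of classes.

Suppose that for every finite F, some component of Y′−F contains e(R) for positive-measure sets of rays from two different classes. Paths in Y′ are more than κ from b and d, and almost every ray diverges from b and d. So we obtain far-out witnesses between representatives of two different classes, which is impossible.

Hence, for some finite F, the class of almost every R is determined by the component of Y′−F containing e(R). The distance between θ(b) and θ(d) therefore lies in a fixed countable set. This contradicts Lemma 4.1(b).

*Case 2: all such Y are recurrent.* Choose H with the rank d ≥ 1 in (Q1) maximal. Then H has finite index in every compactly generated overgroup in L, and infinite index in L. So all translates gY are at finite Hausdorff distance from Y.

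Let Y ⊂ N_c(V). The elements g with d(Y,gY) ≤ c+3κ lie in a compactly generated subgroup. So infinitely many translates g_iY are pairwise more than c+3κ apart. In each, choose a ray that stays at bounded distance from one fixed ray of Y. Any two of these rays have far-out witnesses that go to V in at most c steps, travel in V, and return. All their ray graphs are complete, contradicting Lemma 3.1. ∎

**Proposition 4.6.** *Let P be pointed and not horocyclic, and let W be cocompact. There is ℓ such that every cycle c of X is a sum of cycles of length at most ℓ and cycles contained in (c ∪ N_ℓ(W)) − W.*

*Proof.* Let U be a component of X−W and V a component of X−U. The group L = P_U∩P_V is cocompact on ∂V ⊂ U. We claim that L is compactly generated.

If not, apply (G2) to the connected set X−V. It gives a component of X−N_κ(∂V), outside V, whose stabiliser in L is not compactly generated. By Lemma 4.5, that stabiliser is horocyclic. Now apply Lemma 4.4 three times:

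1. to L and N_κ(∂V), showing that L is horocyclic;
2. to P_U and ∂(X−U), with the component V, showing that P_U is horocyclic;
3. to P and W, showing that P is horocyclic.

This contradiction proves the claim.

There are finitely many orbits of pairs (U,V). By (G2), there is t such that every ∂V lies in one component of U∩N_t(W). For each U met by c, replace every excursion of c outside U by a path in U∩N_t(W). This gives a closed walk c_U in U. The sum c + Σ c_U is supported in N_t(W). The components of N_t(W) fall into finitely many orbits, and they have short cycles by Proposition 4.2. ∎

## 5. Nested separations

Assume from now on that X is inaccessible, and put G = Aut(X). By [CHM, Thm. 7.5], there is a G-invariant nested set of finite separations in which any two ends are separated by a member of minimum possible order. Keep only the members that do this for some pair of ends.

A *side* is one of the two strict sides S, S* of such a separation. The separator is ∂S = ∂S*, and its size is the *order*. We use four properties.

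- For sides S and T, one of S, S* is contained in one of T, T*.
- By Menger's theorem, |∂S| disjoint double rays join an end in S to an end in S*.
- Each side S has a *full* component, meaning one adjacent to every vertex of ∂S.
- A vertex lies in only finitely many of the separators of any given order [Ha2].

An *orientation* of a family of sides is a downward closed subfamily containing exactly one of each pair S, S*. Its *bag* is the set of vertices lying in none of its members. A *point* p is an orientation of all sides with nonempty bag V_p. A *node* v of level n is an orientation of the sides of order at most n with nonempty bag V_v.

Two members of an orientation are comparable or apart. A *direction* is the union of all members containing a given vertex outside the bag. Distinct directions are apart.

The directions of a node are sides. Indeed, a fixed path to the bag would meet all separators of an infinite increasing chain. We call these sides *hubs*. Let X_v be the graph obtained from X by identifying each hub of v to a single vertex. A vertex lies in finitely many bags of level n. So there are finitely many orbits of nodes of level n, and G_v acts on the locally finite graph X_v with compact open stabilisers and finitely many orbits.

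**Lemma 5.1.** *Let D be a direction of a point p.*

*(a) V_p accumulates at no more than one end, so G_p is pointed.*

*(b) D has a full component. If ∂D is finite, then D is a side.*

*(c) The stabiliser of D in G_p is locally elliptic.*

*(d) If V_p is infinite, every E ⊂ D with ∂E finite lies in a member of p.*

*Proof.* (a) A separation between two accumulation ends would have bag vertices on both sides.

(b) Suppose D is a strictly increasing union of sides S_j. Fix x ∈ ∂D. After passing to a subsequence, full components of S_j and S_j* contain fixed neighbours y and y* of x. The component of D containing y is full.

If ∂D is finite, it lies in ∂S_j for large j. The full component containing y* then avoids D∪∂D. So ∂S_j = ∂D for all large j, which is impossible.

(c) Let C be a compact subset of the stabiliser, and let y ∈ D. Choose S ∈ p containing y and Cy. For g ∈ C, the sides S and gS meet, so they are comparable. A strict inclusion would give an infinite increasing chain of bounded order in p. Hence C preserves the finite set ∂S.

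(d) Every end in E differs from the limit end of V_p, so it lies in a member of p. Now use the compactness of E together with its ends. ∎

Fix r ≥ 10. A bag vertex x of a point or node is *regular* if B(x,r) meets exactly two directions and every bag vertex in B(x,r) is adjacent to both. Otherwise it is *singular*. Let Σ_p be the set of singular vertices of p, and call p singular if Σ_p ≠ ∅.

**Lemma 5.2.** *Each vertex is singular for only finitely many points. Hence Σ_p is G_p-cocompact, and there are finitely many orbits of singular points. Given t, every node v of sufficiently high level satisfies:*

*(N1) each singular vertex of v lies in Σ_p for some point p ⊃ v;*

*(N2) for p ⊃ v and x ∈ Σ_p, the hubs of v and the directions of p have the same traces on B(x,t);*

*(N3) d(Σ_p,Σ_q) > t for distinct points p, q ⊃ v.*

*Proof.* Let p_j be points, or nodes of levels tending to infinity, whose bags contain x. Pass to a subsequence converging, side by side, to a point p. We show that if p_j ⊄ p for all j, then x is regular for infinitely many p_j.

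Choose T_j ∈ p with T_j* ∈ p_j. Then x ∈ ∂T_j, so we may assume that all T_j contain a fixed neighbour of x. Let D be the direction of p containing that neighbour. Choose S ∈ p with the same trace as D on B(x,r+1).

For large j we have S ∈ p_j, and hence S ⊂ T_j ⊂ D. So B(x,r) is covered by S, T_j* and vertices adjacent to both. No member T of p_j contains both S and T_j*, since otherwise x ∈ ∂T would have no neighbour in T*. So S and T_j* lie in different directions of p_j, and x is regular for p_j.

This proves the first assertion. It also proves (N1), because nodes p_j ⊂ p eventually have the same traces as p on B(x,r+1). Finally, (N2) and (N3) each concern finitely many orbits of configurations, and each configuration is settled by finitely many sides. ∎

Call a subgraph of X_v *bad* if there is no ℓ such that all its cycles are sums of cycles of X_v of length at most ℓ.

**Proposition 5.3.** *For each singular p with G_p not horocyclic, choose equivariantly a G_p-cocompact set W_p with Σ_p ⊂ W_p ⊂ V_p. At every sufficiently high level there is a node v such that X_v−W has a bad component, where W is the union of the W_p with p ⊃ v.*

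*Proof.* First we show that at every level n some X_v is inaccessible. Let S be a side of order greater than n that separates ends α and β with minimum order. Let v consist of the sides of order at most n that do not contain α. They do not contain β either, so each lies in S or in S*. Hence ∂S ⊂ V_v, and v is a node.

The |∂S| disjoint double rays from α to β project to walks between two ends of X_v, and ∂S separates these ends. Each vertex of X_v lies on at most n of the walks. So at least |∂S|/n vertices are needed to separate the two ends. The orders are unbounded and there are finitely many orbits of nodes, so some X_v is inaccessible. By (Q3), it is bad.

Every cycle of X_v lifts to X through full components. Apply Proposition 4.6 to the finitely many W_p met by the lift, one at a time. By (N3), no step creates an intersection with a new W_q. Projecting back shows that X_v−W is bad. It has finitely many orbits of components, so one component is bad. ∎

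## 6. Directions in line graphs

In this section and the next, assume that X is a line graph, so it has no induced K₁,₃. For z ∈ ∂S, the neighbours of z in S then form a clique, because z also has a neighbour in S*. It follows that sides and directions are connected.

**Lemma 6.1.** *If a direction D has infinite boundary and Q ⊂ D is finite, then exactly one component of D−Q has infinite boundary.*

*Proof.* There are finitely many components, so at least one has infinite boundary. Suppose two do. For each, choose |Q|+1 adjacent vertices of ∂D. Choose a side S ⊂ D with all these vertices in ∂S.

There are disjoint rays from the vertices of ∂S to one end in S. For each of the two components, the ray from some chosen vertex avoids Q. By the clique property, it enters that component and stays there. The two rays can be joined far out in S−Q, a contradiction. ∎

A direction of p is *long* if its stabiliser in G_p is noncompact, and *short* otherwise.

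**Lemma 6.2.** *A point p has finitely many long directions. If it has one, then G_p is horocyclic.*

*Proof.* The second statement follows from the first and Lemma 5.1(c). Suppose there are infinitely many long directions, and fix one, A.

*Step 1: connecting paths.* There are distinct long directions B₁, B₂, …, all different from A, with the following property. For all i ≤ k, there are a constant c and infinitely many disjoint ∂A–∂B_i paths, each having at most c vertices in N_{κ+1}(B₁∪…∪B_k).

If the stabiliser of A has finite orbits on long directions, use translates of a fixed path. Otherwise take the B_i from one infinite orbit, and choose a compact subgroup F with B₁,…,B_k ∈ FB₁. By Lemma 5.1(a), there are far-out paths from ∂A to ∂B₁. Take the subpath from the last vertex within κ of ∂A to the first vertex from there on within κ of some ∂(gB₁), with g ∈ F. Extend both ends by geodesics and translate by F.

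*Step 2: random paths in a side S.* Take disjoint rays from the vertices of ∂S to one end in S. Call their vertices within 3κ of ∂S *states*. Assign to each state a geodesic to a nearest vertex of ∂S. At most b states are assigned to any one vertex, where b depends only on X and κ. Choose a finite connected set Θ ⊂ S, as far from ∂S as we wish, that meets every ray beyond its last state.

Put q = 1/(b+1). From a state, follow its geodesic with probability q. Otherwise follow its ray to the next state, or to Θ if there is no next state. Stop on reaching Θ in this way. One step transforms a mass distribution f on the states into one of squared ℓ² norm at most

((1−q)² + bq²)‖f‖² = (b/(b+1))‖f‖².

Start uniformly on m vertices of ∂S. Summing the geometric series, the expected numbers of visits to the states have ℓ² norm O(m^{−1/2}). So the hitting function h of the walk satisfies

(1)  ‖h·1_{N_{3κ}(∂S)}‖₂ + sup_{y∉Θ} h(y) ≤ C m^{−1/2},

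with C independent of S and Θ.

*Step 3: rays.* List the pairs i ≤ k so that each occurs infinitely often. For the t-th pair, choose a family 𝒬_t of 4^t paths from Step 1, all outside the t-ball about a base vertex.

For each D ∈ {A, B₁, B₂, …}, choose disjoint sets F_t ⊂ ∂D of size 4^t. Choose sides S_t ⊂ D whose boundaries contain F_t, F_{t+1} and those endpoints of paths in 𝒬_t that lie in ∂D. Take Θ_t ⊂ S_t at distance more than 3κ+t from ∂S_t.

Pick z_t ∈ F_t uniformly, and run the walks of Step 2 from z_t and z_{t+1} to Θ_t. Concatenate them, traversing each Θ_t, to obtain an infinite walk R_D in D∪∂D. Do this independently for different D.

By (1) and Borel–Cantelli, R_D is almost surely a ray. It converges to the limit end of V_p. Its hitting function is square-summable on N_{3κ}(X−D), and vanishes at infinity on every bounded neighbourhood of ∂D. By Cauchy–Schwarz, the rays R_D are almost surely spread.

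*Step 4: witnesses.* For the t-th pair (i,k), choose a path from 𝒬_t uniformly. Extend it by new independent walks to the sets Θ_t of A and of B_i. The result joins R_A to R_{B_i}.

Let l ≤ k with l ≠ i. The probability that the result comes within κ of R_{B_l} tends to 0 along the occurrences of (i,k). For the two extensions, this follows from (1) and Cauchy–Schwarz. For the middle path, it follows from the bound c and the decay in Step 3. The probability of meeting a given finite set also tends to 0.

So almost surely R_A has degree k in Γ({R_A, R_{B₁},…,R_{B_k}}) for every k. This contradicts Lemma 3.1. ∎

## 7. Making non-adjacent sets far apart

**Proposition 7.1.** *Let X be an inaccessible line graph satisfying the standing assumption, and let K ≥ 2. There is a connected, locally finite, quasi-transitive, inaccessible graph Z with the following data in X:*

- *connected sets |z| of bounded diameter, for z ∈ V(Z), such that z ↦ |z| is a coarse embedding;*
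- *paths |zw| of bounded length joining |z| to |w|, for zw ∈ E(Z).*

*For C ⊂ V(Z), let |C| be the union of these sets over the subgraph induced by C. If C and C′ are apart in Z, then d(|C|,|C′|) > K.*

*Proof.* Take r = 100K. By Lemma 6.2, each singular point p has exactly one of three types:

- **A:** G_p is horocyclic and p has no long direction;
- **B:** p has a long direction;
- **C:** G_p is not horocyclic.

Only finitely many G_p-orbits of directions meet N_r(Σ_p), and a short direction meets it in a finite set. All choices at singular points below are equivariant.

*Trimming at types B and C.* Let D be a short direction meeting N_r(Σ_p). If ∂D is finite, put E_D = D. Otherwise let E_D be D minus the unique component of D−N_r(Σ_p) with infinite boundary (Lemma 6.1). In both cases ∂E_D is finite. *Trimming* D means removing E_D. For type C, let W_p consist of Σ_p and the bag vertices in the sets ∂E_D.

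*Connecting sets at types A and B.* For Y ⊃ N_r(Σ_p), put

Y⁺ = Y ∪ ⋃{B(x,2K) : x ∈ V_p, d(x,Y) ≤ 2K}.

A direction within 2K of a vertex y ∈ Y⁺ meets the component of y, at a vertex within 2K+1 of y. For y ∈ Y, this holds by construction. Otherwise y lies in an added ball with a regular centre, and the direction is adjacent to that centre.

For type B, put Y_p = N_ρ(Σ_p)⁺. Choose ρ so large that every ball B(x,ρ) with x ∈ Σ_p meets all long directions, and every N_r(∂E_D) lies in one of these balls. The preceding property then also holds for the trimmed directions.

For type A, choose for each direction D meeting N_r(Σ_p) a finite connected set F_D ⊂ D containing D∩N_r(Σ_p). Let Y be the union of N_r(Σ_p) and the sets F_D. Form Y_p from Y⁺ by adding every geodesic γ of length at most K between two different components.

Consider such a γ. Its ends are within 4K of vertices y, y′ of Y in the respective components. These vertices are not in a common direction, so a geodesic between them contains a bag vertex x. This vertex is regular, since otherwise B(x,r) ⊂ Y. Let D, D′ be its two directions.

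Every component of Y meeting B(x,50K) contains F_D or F_{D′}. Indeed, from a bag vertex of Y in this ball, take one step towards Σ_p, and if necessary one more into D. So within 10K of γ there are only the directions D, D′ and the two components of Y⁺ that γ joins. Adding these geodesics therefore creates no new close pairs.

We have obtained cocompact sets Y_p, with finite components by (G1), such that:

- (i) a direction within 2K of a component of Y_p meets that component (for type B, this refers to trimmed directions);
- (ii) for type A, different components are more than K apart;
- (iii) for type B, every component meets every long direction.

*The graph.* Choose v by Proposition 5.3, at a level so high that (N1)–(N3) hold for a radius t much larger than all the bounded sets above. By Lemma 5.1, we may assume that each E_D at a point p ⊃ v lies in one hub. Discard the hubs of the form D = E_D. The *core* of any other hub is what remains after removing all the sets E_D inside it.

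Cores are connected at high levels. Indeed, D∩∂E_D lies in a finite connected subset of D−E_D, which we may assume lies in the hub. This subset avoids the sets removed at other points, since those contain no bag vertices and their boundaries are far away. So paths in the hub can be rerouted around each E_D.

Join two retained hubs in either of the following cases, and choose a corresponding path between their cores.

- **(E1)** Their cores are joined by a path of length at most K through a regular vertex of v. Use that path.
- **(E2)** Their cores meet one component of some Y_p with p ⊃ v, and, if p has type B, one of the hubs lies in a long direction of p. Use a path in that component.

The resulting graph is locally finite and G_v-cocompact. We check that whenever two cores or paths are within K of each other, a hub belonging to one is equal or adjacent to a hub belonging to the other.

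- *Two cores.* A geodesic between them contains a bag vertex. If that vertex is regular, (E1) applies. If it is singular, then either its point has type A, or trimming forces both directions to be long. So (E2) applies.
- *An (E1) path, and a core or another (E1) path.* Only two hubs meet the r-ball about the regular vertex.
- *An (E2) path, and a core or an (E1) path.* Use (i).
- *Two (E2) paths.* They belong to the same point, by (N3). For type A, use (ii). For type B, (iii) and (N2) show that their ends in long directions are equal or adjacent.

*Inaccessibility.* Let X⁰ be a bad component of X_v−W. Call singular vertices, bag vertices in some ∂E_D, and discarded hubs *exceptional*. A non-exceptional bag vertex gives an (E1) edge between its two hubs, and adjacent regular vertices have the same two hubs. Exceptional vertices of type C lie in W or are isolated in X_v−W.

A connected set of other exceptional vertices is finite, and its bag vertices lie in one component of some Y_p. By (i) and the choice of ρ, the core of every retained hub within X_v-distance 2 of this set meets that component. These hubs are connected by (E2) edges.

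So X⁰, which is infinite, contains retained hubs, and they all lie in one component Z of our graph. By cocompactness, the inclusion X⁰ → X_v factors through Z by coarsely Lipschitz maps, up to bounded distance. Since X⁰ is bad, Z does not have short cycles. By (G4), Z coarsely embeds in X and so has no asymptotic K_ω. Corollary 4.3, applied to Z, shows that Z is inaccessible.

Finally, let |z| be a connected subset of the core of z containing the ends of its paths. Cocompactness lets us bound the diameters of these sets. ∎

## 8. Proof of Theorem A

By Corollary 4.3, it suffices to rule out an inaccessible X satisfying the standing assumption. Passing to the line graph and changing κ, assume that X is a line graph. Take Z from Proposition 7.1 with K = 10κ.

Since Z has no asymptotic K_ω, Sections 4 and 5 apply to it. From now on, points, nodes and hubs refer to Z, with r = 10 and W_p = Σ_p.

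**Blocks.** Let p be a singular point with horocyclic stabiliser. Group its directions into *blocks*, generated by the relation of being adjacent to a common regular vertex. Call a block *large* if it is adjacent to infinitely many singular vertices, and *small* otherwise.

Choose a full component of each direction in a block. These components and the regular vertices of the block lie in one component of Z−Σ_p, and different blocks give different components. By (G1) and Lemma 4.4, there are finitely many large blocks.

A small block, together with its regular vertices, has finite boundary and avoids the infinite set Σ_p. By Lemma 5.1(a,b), it consists of finitely many sides and finitely many regular vertices. There are finitely many orbits of small blocks.

**Sites.** Choose a finite connected set Q ⊂ Z that contains, for each large block, an adjacent singular vertex and all neighbours of that vertex. A *colour* is a nonempty proper subset of the set of large blocks.

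For any d, we can choose coloured translates gQ, called *sites*, that are pairwise more than d apart and such that each colour is coarsely dense in Σ_p. To do so, take one finite configuration of distant translates containing every colour, and translate it along a sufficiently sparse net in the stabiliser of p. We fix d below.

After choosing the sites, take v from Proposition 5.3 at a sufficiently high level. Discard the hubs that belong to small blocks at points p ⊃ v.

**Pieces.** For each retained hub S, choose a full component C_S, and call |C_S| ⊂ X a *vertex piece*. For each pair S, S′ of retained hubs adjacent to a common regular vertex, choose one such vertex x and neighbours c ∈ C_S and c′ ∈ C_{S′} of it. Call |{c,x,c′}| an *edge piece*.

By regularity and Proposition 7.1, any two pieces are more than 10κ apart, unless they are an edge piece and one of its ends. By (N2), at each point p ⊃ v considered above, every piece belongs to a single large block.

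**Links.** Consider a site gQ of colour I. Let Y be the union of the pieces in the blocks of I, and let Y′ be the union of the other pieces. The connected set |gQ| meets both. So it contains a path from N_{2κ}(Y) to N_{2κ}(Y′) that stays at distance at least 2κ from all pieces.

Extend each end of this path in three steps.

1. Follow a geodesic of length 2κ to a piece.
2. If the endpoint is more than 4κ from every vertex piece, it lies in an edge piece. Walk inside that edge piece until first within 4κ of a vertex piece.
3. Follow a geodesic to the unique vertex piece within distance 4κ.

Call the result a *link*. Each vertex of an extension is either within 6κ of the final vertex piece, or more than 2κ from all vertex pieces and within 2κ of an edge piece incident with the final one. So a link comes within κ only of its two end pieces and of edge pieces incident with them.

Links stay within a bounded distance of |gQ|, and this bound is independent of d and of the level. Fix d so large that different links are more than κ apart. For links at different points, use (N3).

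Let Z′ be the graph on the retained hubs whose edges are the edge pieces and the links. Vertex-disjoint subgraphs of Z′ are realised in X at distance greater than κ.

It follows that **Z′ has no K_ω minor**. Otherwise it also has, as a minor, K_ω with every edge subdivided twice. Enlarge each original branch set by the adjacent subdivision sets, and route each edge path through its own two subdivision sets. This gives a κ-fat K_ω in X.

**The contradiction.** Let Z⁰ be a bad component of Z_v−W. We show that its retained hubs span a component of Z′ quasi-isometric to Z⁰.

Adjacent vertices of Z′ are at bounded distance in Z_v−W, since the end hubs of a link are within distance 3 of its site.

Conversely, consider a path in Z⁰ between two retained hubs, with no retained hub in its interior. If it contains no singular vertex, its ends are equal or joined by an edge piece. Otherwise it passes through singular vertices and small blocks of a single point p with horocyclic stabiliser. These singular vertices lie in one component of a fixed neighbourhood of Σ_p. By (G1), both end hubs therefore meet a ball B(x,t₁) with x ∈ Σ_p, where t₁ is independent of the level.

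Enlarge t₁ so that every such ball contains the 3-neighbourhood of a site of each colour. By cocompactness, there is t₂ such that any two directions of the same block that meet B(x,t₁) are connected through regular vertices in B(x,t₂). Neither constant depends on the level, so we may assume (N2) for the radius t₁+t₂+r+1.

Then any two hubs of the same large block that meet B(x,t₁) are at bounded distance in Z′. The links in this ball cross every bipartition of the large blocks, so they connect all the large blocks. Hence the two end hubs are at bounded distance in Z′. Retained hubs are coarsely dense in Z⁰ by cocompactness, which proves the quasi-isometry.

Thus the quasi-transitive graph Z⁰ is quasi-isometric to a graph with no K_ω minor. By (Q5), it has short cycles. This contradicts the badness of Z⁰. So X is accessible, and Theorem A follows from Corollary 4.3. ∎

## References

- [AD] S. Albrechtsen, J. Davies, *Counterexample to the conjectured coarse grid theorem*, arXiv:2508.15342.
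- [B+] N. Bowler, C. Elbracht, J. Erde, J. P. Gollin, K. Heuer, M. Pitz, M. Teegen, *Ubiquity in graphs II*, arXiv:1809.00602.
- [BLPP] É. Bonnet, H. Le, M. Pilipczuk, M. Pilipczuk, *Coarse balanced separators in fat-minor-free graphs*, arXiv:2604.11318.
- [CHM] J. Carmesin, M. Hamann, B. Miraftab, *Canonical trees of tree-decompositions*, arXiv:2002.12030.
- [CJ] A. Casson, D. Jungreis, *Convergence groups and Seifert fibered 3-manifolds*, Invent. Math. 118 (1994).
- [DHIM] J. Davies, R. Hickingbotham, F. Illingworth, R. McCarty, *Fat minors cannot be thinned (by quasi-isometries)*, 2024.
- [EG] L. Esperet, U. Giocanti, *Coarse geometry of quasi-transitive graphs beyond planarity*, arXiv:2312.08902.
- [EGL] L. Esperet, U. Giocanti, C. Legrand-Duchesne, *The structure of quasi-transitive graphs avoiding a minor with applications to the domino problem*, arXiv:2304.01823.
- [Ga] D. Gabai, *Convergence groups are Fuchsian groups*, Ann. of Math. 136 (1992).
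- [GP] A. Georgakopoulos, P. Papasoglu, *Graph minors and metric spaces*, Combinatorica (2025).
- [H1] M. Hamann, *Accessibility in transitive graphs*, Combinatorica 38 (2018).
- [H2] M. Hamann, *Tree amalgamations and quasi-isometries*, arXiv:1812.04987.
- [Ha1] R. Halin, *Automorphisms and endomorphisms of infinite locally finite graphs*, Abh. Math. Sem. Univ. Hamburg 39 (1973).
- [Ha2] R. Halin, *Lattices of cuts in graphs*, Abh. Math. Sem. Univ. Hamburg 61 (1991).
- [KL] T. Korhonen, D. Lokshtanov, *Induced-minor-free graphs: separators, subexponential algorithms, and improved hardness results*, SODA 2024.
- [LP] R. Lyons, Y. Peres, *Probability on Trees and Networks*, Cambridge, 2016.
- [M1] J. P. MacManus, *Accessibility, planar graphs, and quasi-isometries*, arXiv:2310.15242.
- [M2] J. P. MacManus, *A note on quasi-transitive graphs quasi-isometric to planar (Cayley) graphs*, arXiv:2407.13375.
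- [M3] J. P. MacManus, *Fat minors in finitely presented groups*, arXiv:2408.10748.
- [M4] J. P. MacManus, *Minor exclusion and planar rigidity*, arXiv:2610.12576.
- [Th] C. Thomassen, *The Hadwiger number of infinite vertex-transitive graphs*, Combinatorica 12 (1992).
- [TW] C. Thomassen, W. Woess, *Vertex-transitive graphs and accessibility*, J. Combin. Theory B 58 (1993).
- [Tr] V. I. Trofimov, *Graphs with polynomial growth*, Math. USSR-Sb. 51 (1985).
- [Tu] P. Tukia, *Homeomorphic conjugates of Fuchsian groups*, J. Reine Angew. Math. 391 (1988).
- [W] W. Woess, *Random Walks on Infinite Graphs and Groups*, Cambridge, 2000.
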